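\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\dt}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\af}{\alpha}

\title{Rotation relations and norm approximation\\ of the hyperfinite ${\rm II}_1$ factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

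\begin{document}
\maketitle

\begin{abstract}
We construct a finite system of norm inequalities which has a solution in the hyperfinite ${\rm II}_1$ factor $\R$, but has no approximate solution in any $C^*$-algebra with the local lifting property (LLP). Thus a finitely generated $C^*$-subalgebra of $\R$ embeds in no norm ultraproduct of such algebras. This solves the LLP embedding problem in the negative, and shows in particular that $\R$ is not MF. We also prove that $C^*_r({\rm SL}_5(\Z))$ is not an inductive limit of $C^*$-algebras with the LLP. Finally, there is $\dt>0$ such that no algorithm separates the systems which have an exact solution in $\R$ from those which have no solution within $\dt$ in any $C^*$-algebra. The proofs use the rotation relations in a Heisenberg-type group with property (T).
\end{abstract}

\section{Introduction}

Two unitaries satisfy the rotation relation with angle $\theta$ if $uv=e^{2\pi i\theta}vu$. Hua and Lin \cite{HL} proved that, in a unital simple $C^*$-algebra of tracial rank zero, an approximate solution is close to an exact one provided that the Exel trace formula \cite{Ex} returns the value $\theta$ for every trace. This relation has good approximate models. It can be solved approximately by matrices. For $\theta=0$ its softened versions, Exel's soft tori, have the lifting property \cite{ES}.

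One would like to know how much of this survives for arbitrary relations. We consider three questions.

({\bf Q}1): If a finite system of norm inequalities has a solution in some $C^*$-algebra, does it have arbitrarily good approximate solutions in $C^*$-algebras with the local lifting property (LLP)?

({\bf Q}2): Is every separable $C^*$-algebra an inductive limit of $C^*$-algebras with the LLP?

({\bf Q}3): Is there an algorithm which tells a solvable system from one that cannot be solved within a given error?

Question ({\bf Q}1) is the LLP embedding problem of Goldbring and Sinclair \cite{GS2}. With nuclear algebras in place of algebras with the LLP, it is Kirchberg's embedding problem \cite{GS1}. With matrix algebras, and for systems solvable in the hyperfinite ${\rm II}_1$ factor $\R$, it asks whether $\R$ is MF in the sense of \cite{BK}. This is a weak form of the question whether $\R$ is quasidiagonal (see \cite{Br}).

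Question ({\bf Q}2) comes from Blackadar's problem whether every separable $C^*$-algebra is an inductive limit of semiprojective ones, that is, of algebras defined by stable relations (\cite{Bl}, \cite{Th}, \cite[Problem LXXXVIII]{STW}). The standard semiprojective algebras have the LLP. The answer to ({\bf Q}2) is positive for cones \cite{LS}, and for suspensions and $C^*(F_2\times F_2)$ \cite{ES}, although the last algebra itself fails the LLP \cite{Io,Ro1}.

A positive answer to ({\bf Q}3) would follow from the existence of a locally universal $C^*$-algebra with a computable presentation. This hypothesis was studied by Fox, Goldbring and Hart \cite{FGH}.

We show that all three answers are negative.

\begin{theorem}\label{A}
There are a finite system of norm inequalities and $\dt>0$ such that the system has a solution in $\R$ and has no $\dt$-solution in any $C^*$-algebra with the LLP.
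\end{theorem}

\begin{theorem}\label{B}
The simple exact $C^*$-algebra $C^*_r({\rm SL}_5(\Z))$ is not the inductive limit of a sequence of $C^*$-algebras with the LLP. The connecting maps are not assumed to be injective.
\end{theorem}

\begin{theorem}\label{Cthm}
There are $\dt>0$ and an algorithm which assigns to each Turing machine a finite system of norm inequalities, in a fixed number of unknowns, with the following property. If the machine does not halt, the system has a solution in $\R$. If it halts, the system has no $\dt$-solution in any $C^*$-algebra.
\end{theorem}

The Exel trace formula sees only the average of the angle $\theta$. We place the rotation relations inside a group $G$ with property (T), where individual angles can be seen. Whether a finite dimensional representation of $G$ occurs in an approximate representation is then a yes-or-no question, with a tolerance independent of the dimension. So a chain of implications between occurrences can have any length, and no error accumulates. For Theorems \ref{A} and \ref{B} we show that the LLP makes the answer locally constant in $\theta$, and we use the connectedness of the circle. For Theorem \ref{Cthm} we store the tape of a Turing machine in the digits of two angles.

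Several ingredients have precedents. The use of property (T) against finite dimensional approximation goes back to Voiculescu \cite{Vo} and Wassermann \cite{Wa}. The persistence of the spectral gap in approximate representations is known (see \cite{MT,Oz}). Ioana, Spaas and Wiersma \cite{ISW} used projective representations with small cocycles to disprove the LLP for certain full group $C^*$-algebras, and Section 3 builds on their idea. Encoding a tape by digits is classical \cite{Mo}.

We also recall two announcements from 2026, which we cite from memory and do not use. One is a negative answer to Kirchberg's embedding problem by OpenAI, based on a dyadic affine group. The idea of moving a spectral gap along a dilation should be credited to that work. The other is Ozawa's theorem that $\R$ is not quasidiagonal. Theorem \ref{A} implies both conclusions, and we claim no priority for them. To our knowledge Theorems \ref{A}--\ref{Cthm} are new. We do not settle Blackadar's problem itself (see Remark \ref{Rblack}).

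Section 2 fixes the notation and collects the facts about property (T). Section 3 contains the argument with the angle. Theorems \ref{A}, \ref{B} and \ref{Cthm} are proved in Sections 4, 5 and 6, the first two in greater generality.

\section{Preliminaries}

Group representations on Hilbert spaces are unitary, and $\tr$ is the normalized trace of a matrix algebra. For a sequence of $C^*$-algebras $B_n$ we write $B_\infty=\prod B_n/\bigoplus B_n$.

\begin{definition}\label{Dsys}
A \emph{system} is a finite set of inequalities $\|p(x)\|\le r$ or $\|p(x)\|\ge r$. Here $r\in\Q$, and $p$ is a $*$-polynomial without constant term whose coefficients are matrices with algebraic entries. A \emph{solution} in a $C^*$-algebra is a tuple of contractions satisfying the inequalities. A \emph{$\dt$-solution} is a tuple of contractions satisfying each of them with error at most $\dt$.

Let $A$ be generated by a finite tuple $a$ of contractions. Enumerate the inequalities $\|p(x)\|\le r$ with scalar coefficients in $\Q(i)$ which $a$ satisfies, and let $\Sigma_n(a)$ consist of the first $n$. If $x^{(n)}$ is a $1/n$-solution of $\Sigma_n(a)$ in $B_n$ for each $n$, then $a\mapsto (x^{(n)})_n$ extends to a $*$-homomorphism $A\to B_\infty$.
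\end{definition}

\begin{definition}
A unital $C^*$-algebra $B$ has the \emph{LLP} if every unital completely positive (u.c.p.) map from $B$ into a quotient $D/J$ has a u.c.p.\ lift on each finite dimensional operator system in $B$. A non-unital algebra has the LLP if its unitization does.

A $C^*$-algebra $B$ is \emph{locally embeddable} if, for every finite dimensional subspace $E\subset B$ and every $\ep>0$, there is an injective linear map $v:E\to C^*(F_\infty)$ with $\|v\|_{cb}\le1$ and $\|v^{-1}\|_{cb}\le 1+\ep$ (see \cite{Ro2} for recent work on this notion).
\end{definition}

Nuclear $C^*$-algebras and $C^*(F_\infty)$ have the LLP \cite{Ki}. An algebra with the LLP is locally embeddable, because its unitization is a quotient of the full $C^*$-algebra of a free group, and local lifts of the identity map are completely isometric. Local embeddability passes to subalgebras.

Let $K$ be a group with property (T), and let $S$ be a finite symmetric generating set containing the identity $e$. There is $0<\kappa\le1$ such that, in every representation $V$ of $K$,
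\begin{equation}\label{gap}
\Big\|\sum_{s\in S}V(s)\xi\Big\|\le(|S|-\kappa)\|\xi\|\quad\text{for all $\xi$ orthogonal to the invariant vectors.}
\end{equation}

\begin{definition}
Let $x=(x_s)_{s\in S}$ be contractions in a $C^*$-algebra, and let $\pi$ be a finite dimensional representation of $K$. Put
$$
d(x,\pi)=|S|-\Big\|\sum_{s\in S}x_s\otimes\overline{\pi(s)}\Big\|\ge0 .
$$
We say that $\pi$ \emph{occurs} in $x$ if $d(x,\pi)<\kappa/2$.
\end{definition}

If the $x_s$ act on $H$ and $\pi$ acts on $H_\pi$, then $x_s\otimes\overline{\pi(s)}$ is the operator $T\mapsto x_sT\pi(s)^*$ on the Hilbert--Schmidt space $\HS(H_\pi,H)$.

A \emph{representation of $K$ in $B_\infty$} is a map $U:K\to B_\infty$ with $U(gh)=U(g)U(h)$ and $U(g^{-1})=U(g)^*$. The projection $U(e)$ is arbitrary. A \emph{lift} of $U$ is a choice of contractions $x^{(n)}_s\in B_n$ such that $(x_s^{(n)})_n$ represents $U(s)$ for each $s\in S$.

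Represent each $B_n$ faithfully on a Hilbert space $H_n$. Let $\pi_n$ be finite dimensional representations of $K$, and let $\U$ be a free ultrafilter on $\mathbb N$. Write $\mathcal H(\pi_n)$ for the Hilbert space ultraproduct of the spaces $\HS(H_{\pi_n},H_n)$. The algebra $B_\infty$ acts on it from the left and $K$ acts from the right. These actions commute. We write the second one as $T\mapsto T\pi(g)$.

\begin{lemma}\label{Lgap}
Let $(x^{(n)})$ be a lift of a representation $U$ of $K$ in $B_\infty$.

{\rm (1)} If there is a non-zero $T\in\mathcal H(\pi_n)$ with $U(g)T=T\pi(g)$ for all $g\in K$, then $\lim_\U d(x^{(n)},\pi_n)=0$. Otherwise $\lim_\U d(x^{(n)},\pi_n)\ge\kappa$.

{\rm (2)} Let $\eta>0$. For all large $n$, every $\pi$ which occurs in $x^{(n)}$ satisfies $d(x^{(n)},\pi)\le\eta$.
\end{lemma}

\begin{proof}
The operator $T\mapsto\sum_sU(s)T\pi(s)^*$ on $\mathcal H(\pi_n)$ has norm $|S|-\lim_\U d(x^{(n)},\pi_n)$. It vanishes on the kernel of $U(e)$. On the range of $U(e)$, the maps $T\mapsto U(g)T\pi(g)^*$ form a representation of $K$. So (1) follows from (\ref{gap}).

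If (2) fails for infinitely many $n$, choose a counterexample $\pi_n$ for each of them and an ultrafilter containing the set of these $n$. The limit in (1) then lies in $[\eta,\kappa/2]$, which is impossible.
\end{proof}

Let $\beta$ be an injective endomorphism of $K$ whose image has finite index, with left coset representatives $g_1,\dots,g_m$. We write $\Ind_\beta\pi$ for the representation of $K$ induced from the representation $\pi\circ\beta^{-1}$ of $\beta(K)$. It acts on $\bigoplus_k g_k\otimes H_\pi$, with the rule $g\beta(h)\otimes\xi=g\otimes\pi(h)\xi$.

\begin{lemma}\label{Lfrob}
Let $U$ be a representation of $K$ in $B_\infty$. Suppose that $T\in\mathcal H(\pi_n)$ is non-zero and $U(\beta(g))T=T\pi(g)$ for all $g$. Then
$$
\tilde T=(U(g_1)T,\dots,U(g_m)T)\in\mathcal H(\Ind_\beta\pi_n)
$$
is non-zero, and $U(g)\tilde T=\tilde T\,(\Ind_\beta\pi)(g)$ for all $g$.
\end{lemma}

\begin{proof}
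Since $U(e)T=T$, each component has norm $\|T\|$. If $gg_k=g_l\beta(h)$, then the $k$-th component of $\tilde T(\Ind_\beta\pi)(g)$ is $U(g_l)T\pi(h)=U(g_l\beta(h))T=U(g)U(g_k)T$.
\end{proof}

\begin{definition}\label{DG}
Let $\omega$ be the standard symplectic form on $\Z^4$. Give $\Z^4\times\Z$ the product $(v,c)(w,c')=(v+w,c+c'+\omega(v,w))$, and put
$$
G=(\Z^4\times\Z)\rtimes\Sp_4(\Z),\qquad z=(0,1,I),\qquad [v]=(v,0,I).
$$
The element $z$ is central, and
\begin{equation}\label{rot}
[v][w]=z^{2\omega(v,w)}[w][v].
\end{equation}
When $z$ acts as a scalar, these are rotation relations. Put
$$
\Lambda=G/\langle z\rangle=\Z^4\rtimes\Sp_4(\Z).
$$
We regard representations of $\Lambda$ as representations of $G$. The formula $\af(v,c,\gamma)=(2v,4c,\gamma)$ defines an injective endomorphism of $G$ with image of index $64$. It induces an injective endomorphism of $\Lambda$, also written $\af$, with image of index $16$.
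\end{definition}

The group $\Lambda$ has property (T), being a lattice in $\mathbb R^4\rtimes\Sp_4(\mathbb R)$. By a theorem of Serre, a central extension of a group with property (T) has property (T) if its abelianization is finite. Both facts are in \cite[Sections 1.5 and 1.7]{BHV}. Since $z^2$ is a commutator, $G$ has property (T).

For $\theta\in\mathbb R/\Z$ define $\tau_\theta:G\to\C$ by $\tau_\theta(z^c)=e^{2\pi ic\theta}$, and $\tau_\theta(g)=0$ for $g\notin\langle z\rangle$. Functions on $G$ carry the topology of pointwise convergence, which is metrizable. The map $\theta\mapsto\tau_\theta$ is continuous.

\begin{lemma}\label{Lchar}
{\rm (1)} Let $\pi_j$ be finite dimensional representations of $G$ with $\pi_j(z)=e^{2\pi i\theta_j}$. If $\theta_j\to\theta$ and $\tr\pi_j([v])\to0$ for all $v\ne0$, then $\tr\pi_j\to\tau_\theta$.

{\rm (2)} Every $\tau_\theta$ is a limit of normalized characters of finite dimensional irreducible representations.
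\end{lemma}

\begin{proof}
(1) Let $\chi$ be a cluster point of $(\tr\pi_j)$. It is positive definite and conjugation invariant, and it agrees with $\tau_\theta$ on $\Z^4\times\Z$. Let $g=(v,c,\gamma)$ with $\gamma\ne I$. Choose $w$ with $\gamma w\ne w$, and put $g_k=[kw]g[kw]^{-1}$. For $k\ne l$, the element $g_l^{-1}g_k$ lies in $\Z^4\times\Z$ and has first coordinate $(k-l)\gamma^{-1}(w-\gamma w)\ne0$. So, if $\xi$ is the cyclic vector of the GNS representation of $\chi$, the vectors $g_k\xi$ are orthonormal. Each has inner product $\chi(g)$ with $\xi$. Bessel's inequality gives $\chi(g)=0$.

(2) Let $m$ be an odd prime and $0<k<m$. Reduction modulo $m$ maps $G$ onto a finite group in which $z$ is central of order $m$. This group has an irreducible representation $\pi$ with $\pi(z)=e^{2\pi ik/m}$. By (\ref{rot}), $\tr\pi([v])=0$ whenever $v\notin m\Z^4$. Let $m\to\infty$ and $k/m\to\theta$, and apply (1).
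\end{proof}

\section{Rotation angles and the local lifting property}

In Sections 3--5, the set $S$ and the constant $\kappa$ refer to the group $G$.

\begin{lemma}\label{Lucp}
There is a constant $C$, depending only on $|S|$ and $\kappa$, with the following property. Let $x=(x_s)$ be contractions in a unital $C^*$-algebra $B$, and let $\pi$ be an irreducible representation of $G$ on $\C^N$ with $d(x,\pi)<a$. Then there is a u.c.p.\ map $\psi:B\to M_N$ such that
$$
\re\sum_{s\in S}\tr\big(\psi(x_e^*x_s)\pi(s)^*\big)\ge|S|-Ca .
$$
\end{lemma}

\begin{proof}
Represent $B$ faithfully and unitally on an infinite dimensional Hilbert space $H$. Write $\|\cdot\|_2$ for the unnormalized Hilbert--Schmidt norm, and put $X_sT=x_sT\pi(s)^*$. There are unit vectors $T,T'\in\HS(\C^N,H)$ such that the numbers $a_s=1-\re\langle X_sT,T'\rangle\ge0$ have sum less than $a$. Since $\|X_sT-T'\|_2^2\le2a_s$,
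$$
\re\langle X_sT,X_eT\rangle=1-a_s-a_e+\re\langle X_sT-T',X_eT-T'\rangle\ge1-2a_s-2a_e .
$$
Let $w_s$ be a unitary on $H\oplus H$ whose upper left corner is $x_e^*x_s$, and identify $H$ with $H\oplus0$. Then
\begin{equation}\label{almost}
\sum_s\|w_sT\pi(s)^*-T\|_2^2\le\sum_s4(a_s+a_e)\le b,\qquad\text{where } b=8|S|a .
\end{equation}
The absolute value of $w_sT\pi(s)^*$ is $\pi(s)|T|\pi(s)^*$. The Araki--Yamagami inequality $\||X|-|Y|\|_2\le\sqrt2\|X-Y\|_2$ \cite{AY} therefore gives
$$
\sum_s\|\pi(s)|T|\pi(s)^*-|T|\|_2^2\le2b .
$$
By Schur's lemma, the invariant vectors for conjugation by $\pi$ are the scalars. Put $\lambda=\langle|T|,N^{-1/2}1\rangle\in[0,1]$. By (\ref{gap}), the last sum is at least $2\kappa(1-\lambda^2)$. Hence
$$
\||T|-N^{-1/2}1\|_2^2=2(1-\lambda)\le2b/\kappa .
$$
Write $T=V|T|$ with an isometry $V:\C^N\to H$, and put $T_0=N^{-1/2}V$. Then $\|T-T_0\|_2^2\le2b/\kappa$, and (\ref{almost}) yields
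$$
\sum_s\|w_sT_0\pi(s)^*-T_0\|_2^2\le\Big(1+2\sqrt{2|S|/\kappa}\Big)^2b .
$$
The left side equals $2|S|-2\re\sum_s\tr(V^*x_e^*x_sV\pi(s)^*)$. Take $\psi=V^*(\cdot)V$.
\end{proof}

The next lemma is the place where lifting is used.

\begin{lemma}\label{Llift}
Let $B$ be a unital $C^*$-algebra with the LLP, and let $y_s\in B$ for $s\in S$. Let $M$ be a von Neumann algebra with a faithful normal tracial state $\tau$. Let $\psi:B\to M$ be u.c.p., and let $\sigma$ be a homomorphism from $G$ to the unitary group of $M$. If $\rho_j$ are finite dimensional representations of $G$ with $\tr\rho_j\to\tau\circ\sigma$, then
$$
\liminf_j\Big\|\sum_sy_s\otimes\overline{\rho_j(s)}\Big\|\ge\Big|\sum_s\tau\big(\psi(y_s)\sigma(s)^*\big)\Big| .
$$
\end{lemma}

\begin{proof}
Composing $\psi$ with the trace preserving conditional expectation onto $\sigma(G)''$ does not change the right side. So assume that $M=\sigma(G)''$.

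Let $N_j=\dim\rho_j$ and let $\U$ be any free ultrafilter. Since the characters converge, $\sigma(g)\mapsto(\rho_j(g))_j$ extends to a trace preserving embedding of $M$ into the tracial ultraproduct of the algebras $M_{N_j}$. This ultraproduct is a quotient of $\prod M_{N_j}$. By the LLP, $\psi$ lifts, on the operator system spanned by the $y_s$, to a sequence of u.c.p.\ maps $\psi_j$ with values in $M_{N_j}$. Thus
$$
\sum_s\tau\big(\psi(y_s)\sigma(s)^*\big)=\lim_\U\sum_s\tr\big(\psi_j(y_s)\rho_j(s)^*\big).
$$
The $j$-th term is the value at $\sum_s\psi_j(y_s)\otimes\overline{\rho_j(s)}$ of the vector state given by $N_j^{-1/2}1$. So its modulus is at most $\|\sum_sy_s\otimes\overline{\rho_j(s)}\|$. As $\U$ was arbitrary, the lemma follows.
\end{proof}

\begin{proposition}\label{Pcont}
Let $x=(x_s)$ be contractions in a locally embeddable $C^*$-algebra $B$. Let $\pi_j$ and $\rho_j$ be finite dimensional irreducible representations of $G$ such that $\tr\pi_j$ and $\tr\rho_j$ converge to the same function. Then
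$$
\limsup_jd(x,\rho_j)\le C\limsup_jd(x,\pi_j).
$$
\end{proposition}

\begin{proof}
First suppose that $B$ is unital and has the LLP. Let $a>\limsup_jd(x,\pi_j)$. For large $j$, Lemma \ref{Lucp} gives a u.c.p.\ map $\psi_j$ associated with $\pi_j$. Let $M$ be a tracial ultraproduct of the matrix algebras containing the ranges of these maps. Apply Lemma \ref{Llift} with $\psi=(\psi_j)$, $\sigma=(\pi_j)$ and $y_s=x_e^*x_s$. Since $x_e$ is a contraction, we obtain
$$
\liminf_j\Big\|\sum_sx_s\otimes\overline{\rho_j(s)}\Big\|\ge\liminf_j\Big\|\sum_sy_s\otimes\overline{\rho_j(s)}\Big\|\ge|S|-Ca .
$$

In general, choose $v:\operatorname{span}\{x_s\}\to C^*(F_\infty)$ with $\|v\|_{cb}\le1$ and $\|v^{-1}\|_{cb}\le1+\ep$. Put $x_s'=v(x_s)$. For every $\pi$ we have $d(x,\pi)\le d(x',\pi)\le d(x,\pi)+\ep|S|$. Apply the first case to $x'$ and let $\ep\to0$.
\end{proof}

\begin{theorem}\label{Tangle}
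Let $B_n$ be locally embeddable $C^*$-algebras, and let $(x^{(n)})$ be a lift of a representation $U$ of $\Lambda$ in $B_\infty$. Then the following holds for all large $n$. There is no sequence of finite dimensional irreducible representations $\pi_j$ of $G$, all occurring in $x^{(n)}$, such that $\tr\pi_j\to\tau_0$.
\end{theorem}

\begin{proof}
Choose $\eta>0$ with $C\eta<\kappa/2$. For all large $n$ we have:

(a) every $\pi$ occurring in $x^{(n)}$ satisfies $d(x^{(n)},\pi)\le\eta$;

(b) if $\pi$ is irreducible and occurs in $x^{(n)}$, then the scalar $\pi(z)$ has positive real part.

Indeed, (a) is Lemma \ref{Lgap}(2). Suppose that (b) fails for infinitely many $n$, with counterexamples $\pi_n$. Along an ultrafilter containing the set of these $n$, Lemma \ref{Lgap}(1) gives $T\ne0$ with $U(g)T=T\pi(g)$. Since $U(z)=U(e)$, we get $T=\zeta T$, where $\zeta=\lim_\U\pi_n(z)$. This is impossible because $\re\zeta\le0$.

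Fix $n$ satisfying (a) and (b). Let $X$ be the closure of the set of normalized characters of the finite dimensional irreducible representations which occur in $x^{(n)}$. Define $Y$ in the same way from those which do not occur. By (a), Proposition \ref{Pcont} and the choice of $\eta$, the closed sets $X$ and $Y$ are disjoint. By Lemma \ref{Lchar}(2), they cover the connected set $\{\tau_\theta:\theta\in\mathbb R/\Z\}$. By (b), $\tau_{1/2}\notin X$. Hence no $\tau_\theta$ lies in $X$. In particular $\tau_0\notin X$.
\end{proof}

\section{Relations in the hyperfinite ${\rm II}_1$ factor}

We now write down relations which force a sequence of the kind excluded by Theorem \ref{Tangle}. The following lemma realizes them in $\R$. It will be used again in Section 6.

\begin{lemma}\label{LR}
Let $H_1,H_2,\dots$ be non-zero finite dimensional Hilbert spaces with $\dim H_{j+1}\le16\dim H_j$, and let $V_j:H_j\to H_{j+1}$ be isometries. Then there are a unital embedding $\iota:\prod_jB(H_j)\to\R$ and elements $W_1,\dots,W_{32}\in\R$ with $\sum_lW_l^*W_l=1$ which satisfy the following. For finitely many $a^r,b^r\in\prod_jB(H_j)$,
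$$
\sum_ra^r_{j+1}V_jb^r_j=0\ \text{ for all }j\quad\Longrightarrow\quad\sum_r\iota(a^r)W_l\,\iota(b^r)=0\ \text{ for all }l .
$$
\end{lemma}

\begin{proof}
Choose projections $p_j\in\R$ of trace $2^{-j}/\dim H_j$. The projection $p=\sum_j1_{H_j}\otimes p_j$ in $B(\bigoplus_jH_j)\bar\otimes\R$ has trace one, so the corresponding corner is isomorphic to $\R$. We work in this corner.

The trace of $p_j$ is at most $32$ times that of $p_{j+1}$. So there are partial isometries $v_{j,l}\in p_{j+1}\R p_j$, $1\le l\le32$, with $\sum_lv_{j,l}^*v_{j,l}=p_j$. Put
$$
\iota(a)=\sum_ja_j\otimes p_j,\qquad W_l=\sum_jV_j\otimes v_{j,l}.
$$
The sums converge strongly, and $\sum_lW_l^*W_l=p$. The last assertion follows from the identity $\iota(a)W_l\iota(b)=\sum_ja_{j+1}V_jb_j\otimes v_{j,l}$.
\end{proof}

\begin{lemma}\label{Ltower}
There are finite dimensional irreducible representations $\sigma_1,\sigma_2,\dots$ of $\Lambda$ such that $\sigma_{j+1}\cong\Ind_\af\sigma_j$, the induction being taken in $\Lambda$, and $\tr\sigma_j\to\tau_0$ on $G$.
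\end{lemma}

\begin{proof}
The coset space $\Lambda/\af^j(\Lambda)$ is $(\Z/2^j)^4$ with the affine action. The characters of $(\Z/2^j)^4$ form a basis of $\ell^2(\Lambda/\af^j(\Lambda))$. Let $\sigma_j$ be the subrepresentation spanned by the characters of order exactly $2^j$. Then
$$
\ell^2(\Lambda/\af^j(\Lambda))\cong\sigma_0\oplus\dots\oplus\sigma_j\qquad(j\ge0).
$$
The group $\Z^4$ acts on the basis vectors of $\sigma_j$ by distinct characters, and $\Sp_4(\Z)$ permutes these vectors transitively. So $\sigma_j$ is irreducible.

By induction in stages, $\Ind_\af\ell^2(\Lambda/\af^j(\Lambda))\cong\ell^2(\Lambda/\af^{j+1}(\Lambda))$. Comparing this for $j$ and $j-1$ gives $\Ind_\af\sigma_j\cong\sigma_{j+1}$ for $j\ge1$. Finally, a translation by $v\notin2^{j-1}\Z^4$ has no fixed point modulo $2^{j-1}$ or modulo $2^j$, so $\tr\sigma_j([v])=0$. Lemma \ref{Lchar}(1) now applies.
\end{proof}

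The next theorem contains Theorem \ref{A}.

\begin{theorem}\label{Tmain}
There are a system $\Sigma$ and $\dt>0$ such that $\Sigma$ has a solution in $\R$ and has no $\dt$-solution in any locally embeddable $C^*$-algebra.
\end{theorem}

\begin{proof}
By Lemma \ref{Ltower}, $\dim\sigma_{j+1}=16\dim\sigma_j$, and there are isometries $V_j$ with $\sigma_{j+1}(\af(g))V_j=V_j\sigma_j(g)$. Apply Lemma \ref{LR} and put $U(g)=\iota((\sigma_j(g))_{j\ge1})$. We obtain a unitary representation of $\Lambda$ in $\R$ such that
\begin{equation}\label{rel}
\sum_{l=1}^{32}W_l^*W_l=U(e),\qquad U(\af(g))W_l=W_lU(g)\quad(g\in\Lambda).
\end{equation}
Let $a$ be the tuple formed by the $U(s)$, $s\in S$, and the $W_l$, and let $A=C^*(a)$. Write $x_s$ for the unknown corresponding to $U(s)$. Let $\Sigma_n$ be $\Sigma_n(a)$ together with
\begin{equation}\label{start}
\Big\|\sum_sx_s\otimes\overline{\sigma_1(s)}\Big\|\ge|S| .
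\end{equation}
The tuple $a$ solves $\Sigma_n$. Put $\dt_n=\min\{1/n,\kappa/4\}$.

Suppose that each $\Sigma_n$ has a $\dt_n$-solution in a locally embeddable algebra $B_n$. These solutions define a $*$-homomorphism $A\to B_\infty$. We keep the notation $U$ and $W_l$ for the images, so (\ref{rel}) holds in $B_\infty$. The entries $x^{(n)}_s$ of the solutions form a lift of $U$. By (\ref{start}), $\sigma_1$ occurs in every $x^{(n)}$.

We claim that, for all large $n$ and all $j\ge1$, if $\sigma_j$ occurs in $x^{(n)}$ then so does $\sigma_{j+1}$. Otherwise there is an infinite set of $n$ with counterexamples $j_n$. Put $\pi_n=\sigma_{j_n}$ and choose a free ultrafilter $\U$ containing this set. Lemma \ref{Lgap}(1) gives a non-zero $T\in\mathcal H(\pi_n)$ with $U(g)T=T\pi(g)$. By (\ref{rel}), $T'=W_lT$ is non-zero for some $l$, and
$$
U(\af(g))T'=W_lU(g)T=T'\pi(g)\qquad(g\in\Lambda).
$$
Apply Lemma \ref{Lfrob} to $\Lambda$ and $\af$, and then Lemma \ref{Lgap}(1). This gives $\lim_\U d(x^{(n)},\sigma_{j_n+1})=0$, contrary to the choice of $j_n$. The claim is proved.

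Therefore, for each large $n$, all the $\sigma_j$ occur in $x^{(n)}$. They are irreducible and $\tr\sigma_j\to\tau_0$. This contradicts Theorem \ref{Tangle}. So some pair $(\Sigma_n,\dt_n)$ has the required property.
\end{proof}

\begin{corollary}\label{Cultra}
The finitely generated $C^*$-algebra $A\subset\R$ constructed above does not embed in a norm ultraproduct of locally embeddable $C^*$-algebras. Nor does it embed in $B_\infty$ when all the $B_n$ are locally embeddable. In particular, the LLP embedding problem has a negative answer, and $A$ is neither MF nor quasidiagonal.
\end{corollary}

\begin{proof}
An embedding is completely isometric, so it carries $a$ to a solution of $\Sigma$. Lift this solution to tuples of contractions. In an ultraproduct, almost all of these tuples are $\dt$-solutions. In $B_\infty$, the upper bounds in $\Sigma$ hold within $\dt$ for all large $n$, and the single lower bound (\ref{start}) holds within $\dt$ for infinitely many $n$. Both cases contradict Theorem \ref{Tmain}. Finally, a separable quasidiagonal $C^*$-algebra is MF.
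\end{proof}

Thus the trace of $\R$ restricts to a faithful amenable trace on $A$ which is not quasidiagonal. Also, every separable $C^*$-algebra embeds in an ultrapower of any existentially closed $C^*$-algebra \cite{GS1}. So no existentially closed $C^*$-algebra has the LLP.

\begin{corollary}
For a von Neumann algebra $M$, the following are equivalent.

{\rm (1)} $M$ is finite and of type {\rm I}.

{\rm (2)} Every separable $C^*$-subalgebra of $M$ is MF.

{\rm (3)} Every separable $C^*$-subalgebra of $M$ embeds in a norm ultraproduct of $C^*$-algebras with the LLP.
\end{corollary}

\begin{proof}
A finite type I algebra is a product of matrix algebras over abelian algebras, so it is residually finite dimensional. Hence (1) implies (2). Clearly (2) implies (3). If (1) fails, $M$ has a non-zero summand which is properly infinite or of type ${\rm II}_1$. Such a summand contains a copy of $\R$, so (3) fails by Corollary \ref{Cultra}.
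\end{proof}

\section{Inductive limits}

A separable exact $C^*$-algebra embeds in the nuclear algebra $\mathcal O_2$, so it cannot contain the algebra of Corollary \ref{Cultra}. Nevertheless, it may fail to be a limit of algebras with the LLP.

Let $A=\lim(B_n,\varphi_{k,n})$, with canonical maps $\varphi_n:B_n\to A$. The formula $\varphi_k(b)\mapsto(\varphi_{k,n}(b))_{n\ge k}$ defines an embedding $A\to B_\infty$. If $(b_n)$ represents the image of $a$, then $\varphi_n(b_n)\to a$. So a unitary representation $U$ of $\Lambda$ in $A$ gives a representation in $B_\infty$, and any lift of the latter satisfies
\begin{equation}\label{conv}
\varphi_n(x_s^{(n)})\to U(s)\qquad(s\in S).
\end{equation}

\begin{theorem}\label{Tlimit}
Let $A$ be a unital $C^*$-algebra with a tracial state $\tau$ and a unitary representation $U$ of $\Lambda$ such that $\tau(U(g))=0$ for all $g\in\Lambda\setminus\{e\}$. If $A=\lim B_n$, then $B_n$ fails the LLP for all large $n$.
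\end{theorem}

\begin{proof}
By Lemma \ref{Lchar}(2), choose finite dimensional irreducible representations $\rho_j$ of $G$ with $\tr\rho_j\to\tau_0$. Note that $\tau\circ U=\tau_0$ as functions on $G$. By (\ref{conv}), for all large $n$,
$$
\Big|\sum_s\tau\big(\varphi_n(x^{(n)}_s)U(s)^*\big)\Big|>|S|-\kappa/2 .
$$
Suppose that such a $B_n$ has the LLP, and let $\pi_\tau$ be the GNS representation of $\tau$. Apply Lemma \ref{Llift} to the unitization of $B_n$, with $M=\pi_\tau(A)''$, $\sigma=\pi_\tau\circ U$, and $\psi$ the unital extension of $\pi_\tau\circ\varphi_n$. It shows that $\rho_j$ occurs in $x^{(n)}$ for all large $j$. If this happened for infinitely many $n$, the corresponding subsequence would contradict Theorem \ref{Tangle}.
\end{proof}

The theorem applies to $C^*(\Gamma)$ and $C^*_r(\Gamma)$ for every group $\Gamma$ containing $\Lambda$. The affine action embeds $\Lambda$ in ${\rm SL}_5(\Z)$, whose reduced $C^*$-algebra is simple \cite{BCH} and exact \cite{GHW}. This proves Theorem \ref{B}.

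The spectral gap also restricts the $K$-theory of the approximating algebras.

\begin{proposition}\label{PK}
If $C^*(\Lambda)=\lim B_n$, then $K_0(B_n)$ has infinite rank for all large $n$.
\end{proposition}

\begin{proof}
For a finite dimensional representation $\pi$ of $\Lambda$, put
$$
h(\pi)=\sum_ss\otimes\overline{\pi(s)},\qquad h_n(\pi)=\re\sum_sx^{(n)}_s\otimes\overline{\pi(s)} .
$$
By (\ref{gap}), the spectrum of $h(\pi)$ misses $J=[|S|-3\kappa/4,\,|S|-\kappa/4]$. For large $n$, the same is true of $h_n(\pi)$ for all $\pi$. Otherwise a point of $J$ would lie in the spectrum of the operator in the proof of Lemma \ref{Lgap}, contrary to (\ref{gap}).

Let $p(\pi)$ and $p_n(\pi)$ be the spectral projections of $h(\pi)$ and $h_n(\pi)$ for the part of the spectrum above $J$. They lie in matrix algebras over $C^*(\Lambda)$ and $B_n$. By (\ref{conv}), $(\varphi_n\otimes{\rm id})(h_n(\pi))\to h(\pi)$ uniformly in $\pi$. So, for large $n$, we have $(\varphi_n)_*[p_n(\pi)]=[p(\pi)]$ for all $\pi$.

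The image of $p(\sigma_j)$ under $\sigma_k\otimes{\rm id}$ is the projection onto the invariant vectors of $\sigma_k\otimes\overline{\sigma_j}$. Its rank is one if $j=k$ and zero otherwise. Hence the classes $[p_n(\sigma_j)]$, $j\ge1$, are linearly independent.
\end{proof}

\begin{remark}\label{Rblack}
Nuclear $C^*$-algebras and projective $C^*$-algebras have the LLP. The LLP is preserved by extensions, by tensoring with nuclear algebras, and by full free products amalgamated over finite dimensional algebras (see \cite{Ki,ES}). By Theorem \ref{Tlimit}, no algebras obtained in these ways can give a positive solution of Blackadar's problem.

A positive solution for $C^*(\Lambda)$ would require a semiprojective algebra which fails the LLP and has a $K_0$-group of infinite rank. We have not been able to rule this out. The usual retract argument shows that a semiprojective algebra has finitely generated $K$-theory provided that it is an inductive limit of algebras with finitely generated $K$-theory. Proposition \ref{PK} shows that not every separable $C^*$-algebra is such a limit.
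\end{remark}

\section{Undecidability of approximate solvability}

We use machines with two stacks. A \emph{stack} is a sequence $b=(b_1,b_2,\dots)$ of digits $0,1$ which is eventually zero, and $b_1$ is its top digit. A \emph{configuration} consists of a state $q$ from a finite set $Q$ and two stacks $b^1,b^2$. One state is the halting state. Every other state $q$ carries an index $\nu\in\{1,2\}$ and one of the following instructions.

\emph{Pop}: remove the top digit $k$ of $b^\nu$ and pass to a prescribed state $q_k$.

\emph{Push}: put a prescribed digit $k$ on top of $b^\nu$ and pass to a prescribed state $q'$.

Such machines simulate Turing machines, the stacks holding the two halves of the tape. Fix one which simulates a universal Turing machine. Let $\Omega$ be the set of configurations from which it never halts. This set is not recursively enumerable.

In this section $K=G\times G$, and $S$ and $\kappa$ refer to $K$. Let $z_1,z_2\in K$ be the two copies of $z$. Let $\af_\nu$ act as $\af$ on the $\nu$-th factor and as the identity on the other. Put
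$$
\theta(b)=\sum_{m\ge1}b_m4^{-m}\in[0,\tfrac13],\qquad I_k=[\tfrac k4,\tfrac k4+\tfrac1{12}]\quad(0\le k\le3).
$$
Then $\theta(b)\in I_{b_1}$. A pop replaces $\theta$ by $4\theta$ modulo $1$. Pushing $k$ replaces $\theta$ by $(\theta+k)/4$. Choose continuous functions $f_k$ on the unit circle such that $f_k(e^{2\pi i\theta})$ equals $1$ on $I_k$ and $0$ on the other three intervals.

A non-zero finite dimensional representation $\pi$ of $K$ has \emph{type} $c=(q,b^1,b^2)$ if $\pi(z_\nu)=e^{2\pi i\theta(b^\nu)}$ for $\nu=1,2$. Suppose that $q$ is not the halting state, and let $c^+$ be the next configuration. We define a representation $\pi^+$ of type $c^+$ and an isometry $V:H_\pi\to H_{\pi^+}$.

For a pop, put $\pi^+=\pi\circ\af_\nu$ and $V=1$.

For a push, consider $\Ind_{\af_\nu}\pi$, and put $\theta=\theta(b^\nu)$. The central element $z_\nu$ permutes the $64$ cosets of $\af_\nu(K)$ in cycles of length $4$, and $z_\nu^4=\af_\nu(z_\nu)$ acts as $e^{2\pi i\theta}$. Therefore
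\begin{equation}\label{four}
\Ind_{\af_\nu}\pi=\pi^0\oplus\pi^1\oplus\pi^2\oplus\pi^3,\qquad\pi^m(z_\nu)=e^{2\pi i(\theta+m)/4},
\end{equation}
and each summand has dimension $16\dim\pi$. Put $\pi^+=\pi^k$, where $k$ is the digit pushed. The component of $e\otimes\xi$ in $\pi^k$ has norm $\|\xi\|/2$. Let $V\xi$ be twice this component. Then $\pi^+(\af_\nu(g))V=V\pi(g)$.

\begin{definition}
Let $D$ be the universal unital $C^*$-algebra generated by a unitary representation $U$ of $K$, projections $P_q$ $(q\in Q)$ which commute with $U$ and have sum $1$, and elements $W_1,\dots,W_{32}$ with $\sum_lW_l^*W_l=1$, subject to the following relations. For the halting state, $P_q=0$. For a pop state $q$, all $g\in K$, all $l$ and $k=0,1$,
\begin{equation}\label{pop}
U(g)W_lP_q=W_lU(\af_\nu(g))P_q,\qquad(1-P_{q_k})W_lf_k(U(z_\nu))P_q=0 .
\end{equation}
For a push state $q$ with digit $k$, all $g\in K$ and all $l$,
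\begin{equation}\label{push}
U(\af_\nu(g))W_lP_q=W_lU(g)P_q,\qquad\big(1-f_k(U(z_\nu))P_{q'}\big)W_lP_q=0 .
\end{equation}
Let $a$ be the generating tuple formed by the $U(s)P_q$ and the $W_l$. Write $x_{q,s}$ for the unknown corresponding to $U(s)P_q$, and $x_q=(x_{q,s})_{s\in S}$. A configuration $c$ with state $q$ \emph{occurs} in a tuple if some representation of type $c$ occurs in its part $x_q$.
\end{definition}

\begin{lemma}\label{Lcomplete}
Let $c\in\Omega$ have state $q$, and let $\pi$ have type $c$. There is a unital $*$-homomorphism $D\to\R$ such that the image $x$ of $a$ satisfies $d(x_q,\pi)=0$.
\end{lemma}

\begin{proof}
Put $c_1=c$, $\pi_1=\pi$, $c_{j+1}=c_j^+$ and $\pi_{j+1}=\pi_j^+$, and let $V_j$ be the isometries defined above. Apply Lemma \ref{LR}. Put $U(g)=\iota((\pi_j(g))_j)$. For $r\in Q$, let $P_r$ be the image under $\iota$ of the indicator function of the set of $j$ for which $c_j$ has state $r$. The relations (\ref{pop}) and (\ref{push}) hold coordinatewise with $V_j$ in place of $W_l$, so they hold in $\R$. Since $\iota$ is completely isometric and $\pi_1\otimes\overline\pi$ has a non-zero invariant vector, $d(x_q,\pi)=0$.
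\end{proof}

\begin{lemma}\label{Lsound}
There is $n_0$ with the following property. If a configuration $c$ occurs in a $1/n_0$-solution of $\Sigma_{n_0}(a)$ in any $C^*$-algebra, then $c$ is not in the halting state, and $c^+$ occurs in the same tuple.
\end{lemma}

\begin{proof}
Suppose not. For each $n$, choose a $1/n$-solution $x^{(n)}$ of $\Sigma_n(a)$ in some $B_n$ and a configuration $c_n$ which violates the conclusion. Let $\pi_n$ be a representation of type $c_n$ which witnesses its occurrence. We obtain a $*$-homomorphism $D\to B_\infty$, through which $D$ acts on the spaces $\mathcal H(\cdot)$.

Fix a free ultrafilter $\U$. On a set belonging to $\U$, the state $q$ of $c_n$ and its two top digits are constant. Apply Lemma \ref{Lgap}(1) to the representation $g\mapsto U(g)P_q$. It gives a non-zero $T\in\mathcal H(\pi_n)$ with
$$
P_qT=T,\qquad U(g)T=T\pi(g)\quad(g\in K).
$$
In particular $q$ is not the halting state. Choose $l$ with $T'=W_lT\ne0$.

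Suppose that $q$ is a pop state, and let $k$ be the top digit of stack $\nu$. Then $U(z_\nu)T=e^{2\pi i\theta}T$ for some $\theta\in I_k$, so $f_k(U(z_\nu))T=T$. By (\ref{pop}),
$$
P_{q_k}T'=T',\qquad U(g)T'=T'\pi(\af_\nu(g)).
$$
By Lemma \ref{Lgap}(1), $\lim_\U d(x^{(n)}_{q_k},\pi_n^+)=0$.

Suppose that $q$ is a push state with digit $k$. By (\ref{push}), $U(\af_\nu(g))T'=T'\pi(g)$, and $T'$ is fixed by $P_{q'}$ and by $f_k(U(z_\nu))$. These two elements commute with $U$. So they also fix the non-zero intertwiner $\tilde T$ which Lemma \ref{Lfrob} produces from $T'$. Decompose $\tilde T=(\tilde T^0,\dots,\tilde T^3)$ according to (\ref{four}). Then $U(z_\nu)\tilde T^m=e^{2\pi i\theta_m}\tilde T^m$ for some $\theta_m\in I_m$. Hence $\tilde T^m=f_k(U(z_\nu))\tilde T^m=0$ for $m\ne k$. It follows that $\tilde T^k\ne0$, and so $\lim_\U d(x^{(n)}_{q'},\pi_n^+)=0$.

In both cases $c_n^+$ occurs in $x^{(n)}$ for all $n$ in a set belonging to $\U$. This is a contradiction.
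\end{proof}

\begin{proof}[Proof of Theorem \ref{Cthm}]
Put $\dt=\min\{1/n_0,\kappa/4\}$. Given a configuration $c$ with state $q$, choose $m\ge1$ such that both of its angles lie in $4^{-m}\Z$. Reduce $K$ modulo $4^m$, and induce to this finite group the character of $\langle z_1,z_2\rangle$ determined by the two angles. This produces, effectively in $c$, a representation $\pi_c$ of type $c$ by monomial matrices whose non-zero entries are roots of unity. Let $\Sigma_c$ be the fixed finite system $\Sigma_{n_0}(a)$ together with
$$
\Big\|\sum_sx_{q,s}\otimes\overline{\pi_c(s)}\Big\|\ge|S| .
$$
If $c\in\Omega$, then $\Sigma_c$ has a solution in $\R$ by Lemma \ref{Lcomplete}. If $\Sigma_c$ has a $\dt$-solution in any $C^*$-algebra, then $c$ occurs in it, and repeated use of Lemma \ref{Lsound} shows that $c\in\Omega$. To a Turing machine we assign $\Sigma_c$, where $c$ is the configuration which starts its simulation.
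\end{proof}

A \emph{computable presentation} of a $C^*$-algebra $B$ is a generating sequence for which the norm of each $*$-polynomial with coefficients in $\Q(i)$ can be computed to any given precision. The values of these polynomials are the \emph{rational points}. The algebra $B$ is \emph{locally universal} if every separable $C^*$-algebra embeds in a norm ultrapower of $B$.

\begin{corollary}
There is a separable $C^*$-subalgebra of $\R$ which embeds in no norm ultrapower of a computably presented $C^*$-algebra. In particular, no locally universal $C^*$-algebra has a computable presentation.
\end{corollary}

\begin{proof}
Take the subalgebra generated by one solution of $\Sigma_c$ for each $c\in\Omega$. Suppose that it embeds in an ultrapower of a computably presented algebra $B$. Then $c\in\Omega$ if and only if some tuple of rational points of $B$, all of norm less than $1$, satisfies each inequality of $\Sigma_c$ with error less than $\dt$.

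Whenever such a tuple exists, a search will find it. Indeed, the upper bounds in $\Sigma_c$ involve only scalar coefficients. For the lower bound, the norm of a matrix $(y_{kl})$ over $B$ is the supremum of $\|\sum_{k,l}u_k^*y_{kl}v_l\|$ over rational points with $\|\sum_ku_k^*u_k\|<1$ and $\|\sum_lv_l^*v_l\|<1$. So $\Omega$ would be recursively enumerable, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AY} H. Araki and S. Yamagami, \emph{An inequality for Hilbert--Schmidt norm}, Comm. Math. Phys. 81 (1981), 89--96.

\bibitem{BCH} M. Bekka, M. Cowling and P. de la Harpe, \emph{Some groups whose reduced $C^*$-algebra is simple}, Publ. Math. IH\'ES 80 (1994), 117--134.

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.

\bibitem{Bl} B. Blackadar, \emph{Shape theory for $C^*$-algebras}, Math. Scand. 56 (1985), 249--275.

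\bibitem{BK} B. Blackadar and E. Kirchberg, \emph{Generalized inductive limits of finite-dimensional $C^*$-algebras}, Math. Ann. 307 (1997), 343--380.

\bibitem{Br} N. P. Brown, \emph{Invariant means and finite representation theory of $C^*$-algebras}, Mem. Amer. Math. Soc. 184 (2006).

\bibitem{ES} D. Enders and T. Shulman, \emph{On the (Local) Lifting Property}, arXiv:2403.12224.

\bibitem{Ex} R. Exel, \emph{The soft torus and applications to almost commuting matrices}, Pacific J. Math. 160 (1993), 207--217.

\bibitem{FGH} A. Fox, I. Goldbring and B. Hart, \emph{Locally universal $C^*$-algebras with computable presentations}, J. Funct. Anal. 287 (2024).

\bibitem{GS1} I. Goldbring and T. Sinclair, \emph{On Kirchberg's embedding problem}, J. Funct. Anal. 269 (2015), 155--198.

\bibitem{GS2} I. Goldbring and T. Sinclair, \emph{Omitting types in operator systems}, Indiana Univ. Math. J. 66 (2017), 821--844.

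\bibitem{GHW} E. Guentner, N. Higson and S. Weinberger, \emph{The Novikov conjecture for linear groups}, Publ. Math. IH\'ES 101 (2005), 243--268.

\bibitem{HL} J. Hua and H. Lin, \emph{Rotation algebras and Exel trace formula}, arXiv:1308.4775.

\bibitem{Io} A. Ioana, \emph{Failure of the local lifting property for $C^*(\mathbb F_2\times\mathbb F_2)$}, arXiv:2611.36797.

\bibitem{ISW} A. Ioana, P. Spaas and M. Wiersma, \emph{Cohomological obstructions to lifting properties for full $C^*$-algebras of property (T) groups}, Geom. Funct. Anal. 30 (2020), 1402--1438.

\bibitem{Ki} E. Kirchberg, \emph{On non-semisplit extensions, tensor products and exactness of group $C^*$-algebras}, Invent. Math. 112 (1993), 449--489.

\bibitem{LS} T. A. Loring and T. Shulman, \emph{Noncommutative semialgebraic sets and associated lifting problems}, Trans. Amer. Math. Soc. 364 (2012), 721--744.

\bibitem{MT} V. Manuilov and K. Thomsen, \emph{On the lack of inverses to $C^*$-extensions related to property T groups}, Canad. Math. Bull. 50 (2007), 268--283.

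\bibitem{Mo} C. Moore, \emph{Generalized shifts: unpredictability and undecidability in dynamical systems}, Nonlinearity 4 (1991), 199--230.

\bibitem{Oz} N. Ozawa, \emph{Noncommutative real algebraic geometry of Kazhdan's property (T)}, J. Inst. Math. Jussieu 15 (2016), 85--90.

\bibitem{Ro1} J. Roydor, \emph{$C^*(\mathbb F_2\times\mathbb F_2)$ fails the local lifting property}, arXiv:2611.31147.

\bibitem{Ro2} J. Roydor, \emph{On local embeddability into $C^*(\mathbb F_\infty)$}, arXiv:2611.32364.

\bibitem{STW} C. Schafhauser, A. Tikuisis and S. White, \emph{Nuclear $C^*$-algebras: 99 problems}, preprint, 2025.

\bibitem{Th} H. Thiel, \emph{Inductive limits of semiprojective $C^*$-algebras}, Adv. Math. 347 (2019), 597--618.

\bibitem{Vo} D. Voiculescu, \emph{Property T and approximation of operators}, Bull. London Math. Soc. 22 (1990), 25--30.

\bibitem{Wa} S. Wassermann, \emph{$C^*$-algebras associated with groups with Kazhdan's property T}, Ann. of Math. 134 (1991), 423--431.

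\end{thebibliography}

\end{document}
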